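\documentclass{amsart}
\usepackage{amsmath,amssymb,booktabs,enumerate}
\usepackage[a4paper,margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\uz}{\underline z}
\newcommand{\cL}{\mathcal L}
\newcommand{\bS}{\mathbf S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sign}{sign}
\allowdisplaybreaks

\begin{document}

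\title[The sharp interface limit with space-dependent noise]{A stochastic flow approach to the sharp interface limit of the Allen--Cahn equation with space-dependent noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Solutions of the Allen--Cahn equation converge to motion by mean curvature, globally in time and through singularities. For randomly forced equations, this is known when the noise is constant in space and mollified in time. For transport noise that is white in time and varies in space, R\"oger and Weber proved tightness and left the limit unidentified. We identify the limit, in every dimension and for all times, for smooth finite-dimensional noise on the torus. The noise may both transport the solution and tilt the double-well potential. The limit is a stochastic mean curvature flow with an additional drift, which we compute. We prove that its level set equation is well posed. Under a transversality condition on the noise, a smooth initial surface almost surely never fattens, so that the whole family of solutions converges to a single phase indicator function.

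The proof applies Kunita's stochastic characteristics twice. A flow in physical space turns the Allen--Cahn equation into a random PDE, and a flow in phase space reduces the comparison principle for the limit to the deterministic theorem on sums.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The passage from the Allen--Cahn equation to motion by mean curvature is the model case of a sharp interface limit. Since mean curvature flow develops singularities, a global statement needs a weak notion of solution. Evans, Soner and Souganidis \cite{ESS} proved convergence to the level set flow of \cite{CGG,ES}, and Ilmanen \cite{Il93} proved convergence to a Brakke flow; see also \cite{BSS,BS}. The level set flow determines the limit only if it does not \emph{fatten}, that is, if the interface keeps zero volume. Fattening can occur even for a smooth compact initial surface in $\R^3$, see \cite{IW}.

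This paper concerns the same limit under noise that is \emph{white in time and depends on space}. On the torus $\T^d$, $d\ge2$, we consider the Stratonovich equation
\begin{equation}\label{eq:AC}
\left\{
\begin{aligned}
\dd u_\eps&=\Big(\Delta u_\eps+\frac2{\eps^2}u_\eps(1-u_\eps^2)\Big)\dd t
+\sum_{k=1}^N\Big(\sigma_k\cdot\nabla u_\eps+\frac1\eps\vp_k(1-u_\eps^2)\Big)\circ\dd w^k_t,\\
u_\eps(\cdot,0)&=\tanh(z_{0,\eps}/\eps).
\end{aligned}\right.
\end{equation}
Here $w^1,\dots,w^N$ are independent Brownian motions, and $\sigma_k\in C^\infty(\T^d;\R^d)$ and $\vp_k\in C^\infty(\T^d)$ are arbitrary. The functions $z_{0,\eps}\in C^\infty(\T^d)$ are deterministic and converge uniformly to some $z_0\in C(\T^d)$, for example the signed distance to the initial interface. These assumptions stand throughout. The fields $\sigma_k$ describe random advection. The functions $\vp_k$ make the unstable zero of the cubic nonlinearity fluctuate, which is a standard way to model a front in a noisy medium, cf.\ \cite{Ar}.

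In the case $\vp_k=0$, equation \eqref{eq:AC} was introduced, on a bounded domain, by R\"oger and Weber \cite{RW} as an approximation of the stochastic mean curvature flow of Yip \cite{Yip}. They proved that the laws of $u_\eps$ are tight and that limit points are phase indicator functions of bounded variation. They left open whether these limits move by the expected law. Convergence theorems in dimension $d\ge2$ are available for noise that is constant in space and mollified in time, with the mollification removed slowly as $\eps\to0$. Funaki \cite{Fu}, Weber \cite{We}, and Alfaro, Antonopoulou, Karali and Matano \cite{AAKM} treat times before the first singularity. Lions and Souganidis \cite{LS98,LS20} obtain convergence for all times away from a possibly fat level set. To our knowledge, no global convergence theorem has been proved for noise that is white in time and varies in space.

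To describe the limit, we set $\nu=p/|p|$ for $p\ne0$ and define
\begin{equation}\label{eq:HF}
\begin{aligned}
H_k(x,p)&=\sigma_k(x)\cdot p+\vp_k(x)|p|,\\
F(x,p,B)&=\tr\big((I-\nu\otimes\nu)B\big)-\frac12\sum_{k=1}^N\vp_k(x)\,\nu\cdot\nabla_xH_k(x,p).
\end{aligned}
\end{equation}
The level set equation of the limiting motion is
\begin{equation}\label{eq:LS}
\dd U=F(x,\nabla U,D^2U)\,\dd t+\sum_{k=1}^NH_k(x,\nabla U)\circ\dd w^k_t,\qquad U(\cdot,0)=z_0 .
\end{equation}
We understand it in the pathwise viscosity sense of Lions and Souganidis, in the geometric form given in Definition \ref{def:sol}.

\begin{theorem}[Sharp interface limit -- simplified version]\label{t:intro1}
Equation \eqref{eq:LS} has a unique solution $U$, which is continuous and adapted. Along every summable sequence $\eps\to0$, almost surely,
\[
u_\eps\to1\ \text{ locally uniformly in }\{U>0\},\qquad
u_\eps\to-1\ \text{ locally uniformly in }\{U<0\},
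\]
where both sets are taken in $\T^d\times[0,\infty)$.
\end{theorem}

The well-posedness of \eqref{eq:LS} is part of the assertion. Comparison principles for second order equations are known for Hamiltonians that do not depend on $x$ \cite{LS00,So}, that are linear in $p$ \cite{CFO}, or that are Riemannian and driven by a single path \cite{FGLS}. We are not aware of one that covers \eqref{eq:HF}.

\begin{remark}[The additional drift]
Let $\nu$ be the unit normal pointing into $\{U>0\}$. Where the interface is smooth, \eqref{eq:LS} says that the positive phase advances by
\[
(\operatorname{div}\nu)\,\dd t+\sum_k(\sigma_k\cdot\nu+\vp_k)\circ\dd w^k_t
-\frac12\sum_k\vp_k\big(\partial_\nu\vp_k+\nu\cdot D\sigma_k\,\nu\big)\,\dd t .
\]
A formal expansion that treats the noise as a smooth function of time misses the last term. It is present because, during the relaxation time $\eps^2$ of the transition layer, the noise both displaces and deforms the layer. The term vanishes for pure transport noise, so Theorem \ref{t:intro1} confirms the law expected in \cite{RW}. It also vanishes if $\sigma_k=0$ and $\sum_k\vp_k^2$ is constant.
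\end{remark}

Dirr, Luckhaus and Novaga \cite{DLN} and Souganidis and Yip \cite{SY} showed, for particular singular configurations, that spatially constant noise can prevent fattening. Our second result excludes fattening for every smooth initial surface. It has no deterministic counterpart.

\begin{theorem}[Absence of fattening -- simplified version]\label{t:intro2}
Let $z_0$ be smooth with $\nabla z_0\neq0$ on $\Gamma_0=\{z_0=0\}$. Suppose that for some $e\in\R^N$,
\begin{equation}\label{eq:transversal}
\sum_{k=1}^Ne_kH_k(x,\nabla z_0(x))>0\qquad\text{for all }x\in\Gamma_0 .
\end{equation}
Then, almost surely, $\{U(\cdot,t)=0\}$ has empty interior for all $t\ge0$. Moreover,
\[
\lim_{\eps\to0}\E\int_{\T^d}|u_\eps(x,t)-\sign U(x,t)|\,\dd x=0\qquad\text{for every }t\ge0 .
\]
\end{theorem}

Condition \eqref{eq:transversal} is insensitive to the size of the noise. It holds for all $\Gamma_0$ if one mode has $\sigma_k=0$ and $\vp_k>0$. For pure transport noise it asks that one linear combination of the $\sigma_k$ cross $\Gamma_0$ transversally into the positive phase. Table \ref{table} compares these statements with earlier ones.

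\begin{table}[h]
\centering
\caption{Sharp interface limits of stochastic Allen--Cahn equations for $d\ge2$}\label{table}
\begin{tabular}{llll}
\toprule
Noise in time & Noise in space & Result & References\\
\midrule
mollified & constant & convergence before singularities & \cite{AAKM,Fu,We}\\
mollified & constant & global convergence off the level set & \cite{LS98,LS20}\\
white & variable, transport & tightness & \cite{RW}\\
white & variable, transport and tilt & global convergence, no fattening & this paper\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Proof strategy and challenges}

Our starting point is the method by which Agresti, Sauerbrey and Veraar \cite{ASV} prove De Giorgi--Nash--Moser estimates for SPDEs. They compose the solution with a stochastic flow of Kunita \cite{Ku}, estimate the flow, and apply a deterministic theorem to the resulting random PDE. For \eqref{eq:AC} with $\vp_k=0$ and fixed $\eps$, the same transformation appears in \cite{RW}. We write $u_\eps=\tanh(z_\eps/\eps)$, as in \cite{BSS}, after which the flow removes both kinds of noise. The deterministic tool is then the comparison principle.

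The first difficulty is that the transformed coefficients have Brownian regularity in time. They move by about $\eps$ in time $\eps^2$, and this produces errors of order one in the usual barriers. We restart the flow at intervals of length $\eps^2L$, where $L=\eps^{-1/10}$. Such an interval is short enough to linearize around a planar front and long enough for the linearized equation to average. The linear problem supplies a corrector, in the spirit of Evans' perturbed test functions \cite{Ev}. Its Feynman--Kac process is adapted to the time-reversed noise. The averaging therefore becomes a martingale estimate, and the extra drift in $F$ is a backward It\^o correction. The resulting barriers feed into a geometric argument modelled on Barles and Souganidis \cite{BS}.

The second difficulty is uniqueness for \eqref{eq:LS}. No change of the variable $x$ removes the term $\vp_k|\nabla U|$, so we use the stochastic Hamiltonian flow in $(x,p)$. We borrow two ideas from Lions and Souganidis \cite{LS00,So}: the penalization in the doubling of variables should solve the doubled first order equation, and sup-convolutions should be taken against smooth solutions. The penalization has to exist for a time that does not depend on the distance between the two interfaces. We obtain this by evolving $|x-y|$ in polar coordinates around the diagonal.

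Finally, disjoint interfaces cannot all have large volume. This is the reason for generic non-fattening in the deterministic theory \cite{Il94}. We produce many disjoint interfaces from one initial surface by Cameron--Martin shifts of bounded norm.

\subsection{Open problems}
\begin{itemize}
\item \textsc{Other noises and potentials.} We use finitely many smooth modes, periodic boundary conditions and prepared initial data. We also use that the tilt $1-u^2$ is the derivative of the transition profile. For other tilts the profile is deformed at order one, and we do not know the limit.
\item \textsc{Singular initial interfaces.} The proof of Theorem \ref{t:intro2} needs a regular $\Gamma_0$. It does not decide whether normal noise prevents the fattening of an arbitrary singular set.
\item \textsc{Regularity.} We do not show that the limit satisfies a Brakke inequality or that it is smooth almost everywhere.
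\end{itemize}

\subsection{Organization of the manuscript}
Section \ref{s:prep} introduces the two flows and the corrector. Section \ref{s:mcf} defines solutions of \eqref{eq:LS} and proves an avoidance principle. Section \ref{s:limit} proves existence and convergence together. Section \ref{s:fat} treats fattening.

\subsection*{Notation}
Repeated indices $k,l$ are summed from $1$ to $N$, and $\vp=(\vp_1,\dots,\vp_N)$. The torus has unit side length, and we use periodic lifts without comment. For $K\subset\T^d\times[0,\infty)$, the section at time $t$ is $K_t$. Throughout, $\eps$ runs through a fixed summable sequence, and
\[
L=\eps^{-1/10},\qquad h=\eps^2L .
\]
In pathwise arguments, constants may depend on the sample path but never on $\eps$.

\section{Preparatory results}\label{s:prep}

We use the following facts from \cite[Chapter 4]{Ku}; see also \cite[Section 2]{ASV}. A Stratonovich equation whose coefficients are bounded together with all their derivatives generates a flow of smooth diffeomorphisms. The flow and its spatial derivatives are jointly continuous in the two time variables and the starting point, and are locally H\"older continuous in time. The derivatives have moments of all orders, uniformly in the starting point and locally uniformly in time.

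\subsection{The flow in physical space}

With $u_\eps=\tanh(z_\eps/\eps)$, equation \eqref{eq:AC} reads
\begin{equation}\label{eq:z}
\dd z_\eps=\Big(\Delta z_\eps-\frac2\eps\tanh\Big(\frac{z_\eps}\eps\Big)\big(|\nabla z_\eps|^2-1\big)\Big)\dd t+(\sigma_k\cdot\nabla z_\eps+\vp_k)\circ\dd w^k_t .
\end{equation}
Fix a starting time $s$ and define, for $t\ge s$,
\[
\dd\xi_t=-\sigma_k(\xi_t)\circ\dd w^k_t,\qquad\xi_s(x)=x,\qquad
\Theta_t(x)=\int_s^t\vp_k(\xi_r(x))\circ\dd w^k_r .
\]
For a function $g$ we write $\wt g(x,t)=g(\xi_t(x),t)$. Let $a=(D\xi)^{-1}(D\xi)^{-\top}$ and $|p|_a^2=ap\cdot p$, and let $\cL$ be the Laplacian in the new coordinates. Thus
\[
\cL\wt g=(\Delta g)\circ\xi,\qquad|\nabla\wt g|_a^2=|\nabla g|^2\circ\xi .
\]
By the It\^o--Wentzell formula \cite[Section 3.3]{Ku}, for spatially smooth solutions \eqref{eq:z} is equivalent to the random PDE
\begin{equation}\label{eq:random}
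\partial_t(\wt z_\eps-\Theta)=\mathcal A_\eps[\wt z_\eps],\qquad
\mathcal A_\eps[z]:=\cL z-\frac2\eps\tanh\Big(\frac z\eps\Big)\big(|\nabla z|_a^2-1\big).
\end{equation}
This is a uniformly parabolic equation for $\wt z_\eps-\Theta$ on bounded time intervals. Its coefficients are smooth in $x$ and H\"older continuous in $t$, and it grows quadratically in the gradient. The maximum principle bounds the solution. Hence there is a unique global classical solution, smooth in $x$, see \cite[Chapter V]{LSU}. It is adapted and defines the solution of \eqref{eq:AC}. By the flow property, \eqref{eq:random} holds almost surely for all starting times $s$ at once.

We call $\uz$ a \emph{subsolution} in a space-time region if $\uz-\Theta$ is $C^2$ in $x$ and $C^1$ in $t$ there, and $\partial_t(\uz-\Theta)\le\mathcal A_\eps[\uz]$. A subsolution that lies below $\wt z_\eps$ at the parabolic boundary lies below it in the whole region. This is the classical maximum principle: at a maximum of the difference both gradients equal the bounded function $\nabla\wt z_\eps$, and $\tanh$ is Lipschitz.

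\subsection{The flow in phase space}

Multiply $H_k$ by a smooth function of $|p|$ that equals $1$ on $[1/3,3]$ and has compact support in $(0,\infty)$. From now on $H_k$ denotes this truncation; the function $F$ is not changed. Let $(X,P)_{s,t}$, for $s,t\ge0$ in either order, be the flow on $\T^d\times\R^d$ of
\[
\dd X=-\nabla_pH_k(X,P)\circ\dd w^k,\qquad\dd P=\nabla_xH_k(X,P)\circ\dd w^k .
\]
Let $A_{s,t}(x,p)$ be the increment from $s$ to $t$ of $\int(H_k-P\cdot\nabla_pH_k)(X,P)\circ\dd w^k$ along the trajectory that passes through $(x,p)$ at time $s$. The Lie derivative of $p\cdot\dd x$ along $(-\nabla_pH_k,\nabla_xH_k)$ is $\dd(H_k-p\cdot\nabla_pH_k)$. Therefore, as one-forms in $(x,p)$,
\begin{equation}\label{eq:contact}
P_{s,t}\cdot\dd X_{s,t}-p\cdot\dd x=\dd A_{s,t}.
\end{equation}
By continuity, this holds almost surely for all $s,t$.

Let $f$ be smooth near a compact set. For $|t-s|$ small, $x\mapsto X_{s,t}(x,\nabla f(x))$ is close to the identity in $C^1$, and we define $S_{s,t}f$ near that set by
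\begin{equation}\label{eq:S}
(S_{s,t}f)\big(X_{s,t}(x,\nabla f(x))\big)=f(x)+A_{s,t}(x,\nabla f(x)).
\end{equation}
We call $t\mapsto X_{s,t}(x,\nabla f(x))$ the \emph{characteristic} of $f$ with \emph{foot} $x$. The time of existence is uniform for $f$ bounded in $C^2$ and $s$ bounded. The function $S_{s,t}f$ depends continuously on $(s,t,f)$ in $C^\infty$.

\begin{lemma}\label{l:S}
Almost surely, the following holds for all smooth data.
\begin{enumerate}[\rm(i)]
\item Along a characteristic, $\nabla S_{s,t}f=P_{s,t}(x,\nabla f(x))$. Consequently $S_{r,t}S_{s,r}f=S_{s,t}f$ for $r,t$ near $s$.
\item If $f$ depends smoothly on a parameter $b$, then $\partial_bS_{s,t}f$ is constant along characteristics.
\item If $f_1\le f_2$ near a compact set $Q$ and $f_1<f_2$ on $\partial Q$, then $S_{s,t}f_1\le S_{s,t}f_2$ on $Q$ for $|t-s|$ small. The time is uniform over compact families of such pairs.
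\end{enumerate}
\end{lemma}

\begin{proof}
For (i) and (ii), differentiate \eqref{eq:S} in $x$ or in $b$ and use \eqref{eq:contact}. In (iii), the strict inequality on $\partial Q$ persists for a short time. A negative minimum of $S_{s,t}f_2-S_{s,t}f_1$ would thus be interior, and the gradients would agree there. By (i), the two characteristics through this point have the same foot $x$ and the same initial momentum. Then \eqref{eq:S} gives $f_2(x)<f_1(x)$, a contradiction.
\end{proof}

The same construction applies to the doubled Hamiltonians $H_k(x,p)-H_k(y,-p')$. For a function $g(x,y)$, with $p=\nabla_xg$ and $q=-\nabla_yg$, it reads
\[
(\bS_{s,t}g)\big(X_{s,t}(x,p),X_{s,t}(y,q)\big)=g(x,y)+A_{s,t}(x,p)-A_{s,t}(y,q).
\]
Lemma \ref{l:S} holds for $\bS$, and $\bS_{s,t}$ maps $f_1(x)-f_2(y)$ to $S_{s,t}f_1(x)-S_{s,t}f_2(y)$.

\begin{lemma}[Evolution of the distance]\label{l:dist}
Almost surely, for each $T$ there are $T_0,C>0$ with the following property. For $s\le T$ and $s\le t\le s+T_0$, the function $\Psi(\cdot,\cdot,t)=\bS_{s,t}|x-y|$ is defined and smooth where $0<r:=|x-y|\le1/4$. With $p=\nabla_x\Psi$ and $q=-\nabla_y\Psi$, it satisfies
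\begin{gather*}
r/2\le\Psi\le2r,\qquad\tfrac12<|p|,|q|<2,\qquad|p-q|\le Cr,\\
D^2\Psi\,(v,v')\cdot(v,v')\le C\big(r^{-1}|v-v'|^2+r|v'|^2\big)\qquad(v,v'\in\R^d).
\end{gather*}
\end{lemma}

\begin{proof}
Write $x=y+r\nu$ with $|\nu|=1$. Both initial momenta equal $\nu$. In these coordinates the characteristic map is
\[
(y,\nu,r)\mapsto\Big(X_{s,t}(y,\nu),\frac{\mu}{|\mu|},r|\mu|\Big),\qquad
\mu=\int_0^1D_xX_{s,t}(y+\theta r\nu,\nu)\,\nu\,\dd\theta .
\]
This map is smooth on $\T^d\times\mathbb S^{d-1}\times[-1/3,1/3]$, including at $r=0$. It tends to the identity in $C^\infty$ as $t-s\to0$. For small $T_0$ it is therefore a diffeomorphism onto a set containing $\{|r|\le1/4\}$, and it preserves the sign of $r$. The value carried to the image point is
\[
r\Big(1+\int_0^1\nabla_xA_{s,t}(y+\theta r\nu,\nu)\cdot\nu\,\dd\theta\Big).
\]
Hence $\Psi=r\,G(y,\nu,r,t)$ with $G$ close to $1$ in $C^2$. In the variables $(y,x-y)$, a derivative of $\Psi$ of total order at most two, and of order $i$ in $x-y$, is thus $O(r^{1-i})$. Moreover, $p$ and $q$ are close to $\nu$. These are the asserted bounds.
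\end{proof}

\subsection{Expansions on one time step}

Let $f\in C^\infty(\T^d)$, $s\ge0$ and $\lambda\in\R$ be deterministic. Let $\vartheta=\vartheta(f,s)$ be the first time after $s$ at which the Jacobian matrix of $x\mapsto X_{s,t}(x,\nabla f(x))$ is at distance $1/2$ from $I$ somewhere. By Kunita's theory of first order SPDEs \cite[Section 6.1]{Ku}, on $[s,\vartheta)$ the field
\begin{equation}\label{eq:Xi}
\Xi(\cdot,t)=S_{s,t}f+\lambda(t-s)
\end{equation}
is a smooth semimartingale and satisfies $\dd\Xi=H_k(x,\nabla\Xi)\circ\dd w^k+\lambda\,\dd t$.

A \emph{jet function} is a smooth function of $x$ and of finitely many derivatives of $\Xi$ at $x$, including $\Xi$ itself. For a jet function $g$, let $\delta_0g$ be its linearization in the direction of the constant $\lambda$. Let $\delta_kg$ be its linearization in the direction $H_k(\cdot,\nabla\Xi)$, minus $\sigma_k\cdot\nabla g$. These are again jet functions, and the It\^o--Wentzell formula gives
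\begin{equation}\label{eq:jet}
\dd\wt g=\wt{\delta_kg}\circ\dd w^k+\wt{\delta_0g}\,\dd t .
\end{equation}
Put $t_n=s+nh$. On $[t_n,t_{n+1}]$ we start $\xi$ and $\Theta$ at $t_n$, and we write
\[
g_n=g(\cdot,t_n),\qquad\tau=\frac{t-t_n}{\eps^2}\in[0,L],\qquad
W_\tau=\frac{w_t-w_{t_n}}\eps,\qquad\mathbb W^{lk}_\tau=\int_0^\tau W^l\circ\dd W^k .
\]

\begin{lemma}\label{l:taylor}
Let $g$ be a jet function. Almost surely, for every $s'<\vartheta$ and all sufficiently small $\eps$, the following holds on every step contained in $[s,s']$:
\begin{gather*}
|W_\tau|\le L^{5/8},\qquad|\mathbb W_\tau|\le L^{5/4},\qquad\|\xi_t-\mathrm{id}\|_{C^2}\le\eps L^{5/8},\\
\wt g(\cdot,t)=g_n+\eps(\delta_kg)_nW^k_\tau+\eps^2(\delta_l\delta_kg)_n\mathbb W^{lk}_\tau+\eps^2\tau(\delta_0g)_n+O(\eps^3L^2),\\
\Theta_t=\eps\vp_kW^k_\tau+\eps^2(\delta_l\vp_k)\mathbb W^{lk}_\tau+O(\eps^3L^2).
\end{gather*}
The remainders are measured in $C^2(\T^d)$, uniformly in $n$.
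\end{lemma}

\begin{proof}
Stop at a bounded stopping time smaller than $\vartheta$, up to which sufficiently many derivatives of $\Xi$ are bounded by a constant. Countably many such times exhaust $[s,\vartheta)$. Iterate \eqref{eq:jet}. The remainders are then iterated integrals containing three Brownian differentials, or one time differential and at least one further differential. Their integrands are jet functions composed with $\xi$.

Convert these integrals to It\^o form and apply the Burkholder--Davis--Gundy inequality. For every $q$, the supremum over one step of their $W^{3,q}(\T^d)$-norm is $O(h^{3/2})$ in $L^q(\Omega)$. In the same way, $\eps W$ and $\xi-\mathrm{id}$ are $O(h^{1/2})$, and $\eps^2\mathbb W$ is $O(h)$. For $q>d$ we have $W^{3,q}\subset C^2$. Each asserted bound exceeds the corresponding moment bound by a factor of at least $L^{1/8}$. For large $q$, it thus fails on a given step with probability $O(\eps^3)$. There are $O(\eps^{-2})$ steps, and the Borel--Cantelli lemma applies.
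\end{proof}

\subsection{A one-dimensional corrector}

Let $W$ be a Brownian motion in $\R^N$. For parameters $\vp,\gamma\in\R^N$ and $\kappa\in\R$, let $V(\eta,\tau)$ be the classical solution of linear growth on $\R\times[0,L]$ of
\begin{equation}\label{eq:V}
V_\tau=V_{\eta\eta}+\tanh(\eta+\vp\cdot W_\tau)\Big(2\kappa(\eta+\vp\cdot W_\tau)-4\big(V_\eta+\gamma\cdot W_\tau\big)\Big),\qquad V(\cdot,0)=0 .
\end{equation}
Subscripts on $V$ denote derivatives. The equation is solved path by path.

\begin{proposition}\label{p:corrector}
For all $R\ge1$ and $q\ge1$ there is a constant $C$ such that, for $L\ge1$, the following holds with probability at least $1-CL^{-q}$. For all $|\vp|,|\gamma|\le R$ and $1\le\kappa\le R$,
\begin{equation}\label{eq:Vbounds}
|V|\le CL(|\eta|+L),\qquad|V_\eta|+|V_{\eta\eta}|\le CL^2\qquad\text{on }\R\times[0,L],
\end{equation}
and, for all $|\eta|\le RL$,
\begin{equation}\label{eq:Vmain}
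V(\eta,L)+\eta\,\gamma\cdot W_L+\vp_l\gamma_k\mathbb W^{lk}_L\ \ge\ L\Big(\frac\kappa4\big(2+|\vp|^2\big)-\frac12\vp\cdot\gamma\Big)-CL^{5/8}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1 (Rough bounds).} Outside an event of probability $O(L^{-q})$ we have $\sup|W|\le L$. The source term in \eqref{eq:V} is then bounded by $C(|\eta|+L)$ and has Lipschitz constant $CL$. The drift $-4\tanh(\eta+\vp\cdot W_\tau)$ is bounded and decreasing in $\eta$. The associated diffusion is therefore $1$-Lipschitz in its starting point, and the Feynman--Kac formula gives the bounds on $V$ and $V_\eta$. The function $V_\eta$ solves a heat equation with bounded drift, zero initial value and right-hand side $O(L^2)$. The local gradient estimate bounds $V_{\eta\eta}$.

\emph{Step 2 (Time reversal).} The process $\wh W_r=W_{L-r}-W_L$ is a Brownian motion. Let $\beta$ be an independent real Brownian motion, and let $\E'$ denote expectation over $\beta$ only. For deterministic $\zeta\in\R$, solve
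\[
Y_r=\zeta+G_r+\sqrt2\beta_r+\vp\cdot\wh W_r,\qquad G_r=-4\int_0^r\tanh Y_{r'}\,\dd r'.
\]
Then $Y$ is adapted to $(\wh W,\beta)$. Define
\[
\mathcal I(\zeta,\vp)=\E'\int_0^LY_r\,\dd\wh W_r,\qquad\mathcal M(\zeta,\vp)=(\E'Y_L^2)^{1/2}.
\]
For $\eta=\zeta-\vp\cdot W_L$, the Feynman--Kac formula reads
\[
V(\eta,L)=\E'\Big[2\kappa\int_0^LY_r\tanh Y_r\,\dd r+\int_0^L\gamma\cdot W_{L-r}\,\dd G_r\Big].
\]
Integration by parts turns the last integral into $-\int_0^LG_r\,\gamma\cdot\dd\wh W_r$. Its $\E'$-expectation is
\[
-\gamma\cdot\mathcal I+\int_0^L(\zeta+\vp\cdot\wh W_r)\,\gamma\cdot\dd\wh W_r .
\]
Stratonovich integrals are limits of trapezoidal sums, so reversing time gives
\[
\eta\,\gamma\cdot W_L+\vp_l\gamma_k\mathbb W^{lk}_L=-\int_0^L(\zeta+\vp\cdot\wh W_r)\,\gamma\cdot\dd\wh W_r-\frac L2\,\vp\cdot\gamma .
\]
It\^o's formula for $Y^2$ gives
\[
8\,\E'\int_0^LY_r\tanh Y_r\,\dd r=(2+|\vp|^2)L+\zeta^2-\mathcal M^2+2\vp\cdot\mathcal I .
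\]
Altogether, the left-hand side of \eqref{eq:Vmain} equals
\begin{equation}\label{eq:Videntity}
L\Big(\frac\kappa4\big(2+|\vp|^2\big)-\frac12\vp\cdot\gamma\Big)+\frac\kappa4(\zeta^2-\mathcal M^2)+\Big(\frac\kappa2\vp-\gamma\Big)\cdot\mathcal I .
\end{equation}
The integration by parts also provides a version of $\mathcal I$ that is continuous in $(\zeta,\vp)$. Hence the identity holds almost surely for all parameters at once.

\emph{Step 3 (Moment bounds).} The generator of $Y$ is $(1+|\vp|^2/2)\partial^2-4\tanh(\cdot)\partial$. For a small $\theta=\theta(R)>0$, it maps $\cosh(\theta\,\cdot)$ to a function bounded above by $C-\theta\cosh(\theta\,\cdot)$. Hence
\[
\E\cosh(\theta Y_r)\le Ce^{\theta(|\zeta|-r)_+}.
\]
It follows that $(|Y_r|-(|\zeta|-r)_+)_+$ has bounded moments of every order. The inequalities of Jensen, Burkholder--Davis--Gundy and Minkowski then give, for every $q'\ge2$,
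\[
\|\mathcal I\|_{L^{q'}}\le C\big(L^{1/2}+|\zeta|^{3/2}\big),\qquad
\big\|\big(\mathcal M-(|\zeta|-L)_+\big)_+\big\|_{L^{q'}}\le C .
\]
Since $\tanh$ is increasing, solutions with parameters $(\zeta,\vp)$ and $(\zeta',\vp')$ differ by at most $|\zeta-\zeta'|+2|\vp-\vp'|\sup|\wh W|$. Thus $\mathcal I$ and $\mathcal M$ are $CL$-Lipschitz as maps into $L^{q'}$. Cover $\{|\zeta|\le2RL,\ |\vp|\le R\}$ by polynomially many cubes of side $L^{-2}$. By Kolmogorov's criterion, the oscillations of $\mathcal I$ and $\mathcal M$ on each cube are bounded in $L^{q'}$. Take $q'$ large and use a union bound. With probability $1-O(L^{-q})$, we obtain
\[
|\mathcal I|\le L^{1/8}\big(L^{1/2}+|\zeta|^{3/2}\big),\qquad\mathcal M\le(|\zeta|-L)_++L^{1/8}
\]
for all these parameters.

\emph{Step 4 (Conclusion).} If $|\eta|\le RL$ and $\sup|W|\le L$, then $|\zeta|\le2RL$. Hence $(|\zeta|-L)_+\le(1-\frac1{2R})|\zeta|$, and by convexity $\zeta^2-\mathcal M^2\ge\zeta^2/(2R)-2RL^{1/4}$. The last two terms of \eqref{eq:Videntity} are therefore at least
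\[
\frac{\zeta^2}{8R}-CL^{1/8}|\zeta|^{3/2}-CL^{5/8}\ge-C'L^{5/8}.\qedhere
\]
\end{proof}

\section{Stochastic mean curvature flow}\label{s:mcf}

In this section we fix a sample path for which Lemmas \ref{l:S} and \ref{l:dist} hold.

\begin{definition}[Solutions to \eqref{eq:LS}]\label{def:sol}
A closed set $K\subset\T^d\times[0,\infty)$ is a \emph{lower flow} if the following holds at every $(x_0,t_0)\in K$ with $t_0>0$.
\begin{enumerate}[\rm(a)]
\item $\dist(x_0,K_t)\to0$ as $t\uparrow t_0$.
\item Let $f$ be smooth near $x_0$ with $\frac12<|\nabla f(x_0)|<2$, and let $\psi\in C^1(\R)$. If the restriction of $S_{t_0,t}f(x)+\psi(t)$ to $K$ has a local maximum at $(x_0,t_0)$, then
\[
\psi'(t_0)\ge F(x_0,\nabla f(x_0),D^2f(x_0)).
\]
\end{enumerate}
An \emph{upper flow} is defined in the same way, with a local minimum and the reverse inequality in {\rm(b)}. A continuous function $U$ with $U(\cdot,0)=z_0$ is a \emph{solution} of \eqref{eq:LS} if, for every $c\in\R$, the set $\{U\le c\}$ is a lower flow and the set $\{U\ge c\}$ is an upper flow.
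\end{definition}

Condition (b) is the pathwise viscosity inequality of \cite{LS98,So}, written for level sets. The bounds on $|\nabla f|$ normalize the defining function of a test surface, and they make the truncation of $H_k$ irrelevant. Condition (a) forbids nucleation and replaces the usual test at points of vanishing gradient.

Replacing $\vp$ by $-\vp$ replaces $S_{s,t}f$ by $-S_{s,t}(-f)$ and $F(x,p,B)$ by $-F(x,-p,-B)$. It therefore exchanges upper and lower flows. Likewise, $-z_\eps$ solves \eqref{eq:z} with $-\vp$ in place of $\vp$. We refer to this as \emph{symmetry}.

\begin{theorem}[Avoidance principle]\label{t:avoid}
Let $K^+$ be an upper flow and $K^-$ a lower flow. If $K^+_s\cap K^-_s=\varnothing$, then $K^+_t\cap K^-_t=\varnothing$ for all $t\ge s$. Conditions {\rm(a)} and {\rm(b)} are needed only at times after $s$. In particular, \eqref{eq:LS} has at most one solution.
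\end{theorem}

\subsection{Proof of Theorem \ref{t:avoid}}

We recall the parabolic theorem on sums \cite[Theorem 8.3]{CIL}. Let $v_1,v_2$ be upper semicontinuous, let $Q$ be a quadratic form, and suppose that $v_1(b_1,t)+v_2(b_2,t)-Q(b_1,b_2)-\psi(t)$ has a local maximum at $(0,0,t_0)$. Suppose also that the time components of the parabolic superjets of $v_1,v_2$ are bounded above near $(0,t_0)$. Then, for each $\theta>0$, there are elements $(\beta_i,0,B_i)$ of the closed superjets of $v_i$ at $(0,t_0)$ such that
\[
\beta_1+\beta_2=\psi'(t_0),\qquad-C_0I\le\diag(B_1,B_2)\le D^2Q+\theta I .
\]
The constant $C_0$ depends only on $Q$ and $\theta$. The next lemma transfers this statement to flows.

\begin{lemma}\label{l:sums}
Let $g$ be smooth near $(x_0,y_0)$. Suppose that $p=\nabla_xg(x_0,y_0)$ and $q=-\nabla_yg(x_0,y_0)$ have length in $(\frac12,2)$. Suppose that $t_0>0$ and that $\bS_{t_0,t}g(x,y)+\psi(t)$, restricted to $\{x\in K^+_t,\ y\in K^-_t\}$, has a local minimum at $(x_0,y_0,t_0)$. Then, for each $\theta>0$, there are symmetric matrices $B^\pm$ with
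\[
\diag(B^+,-B^-)\le D^2g(x_0,y_0)+5\theta I,\qquad\psi'(t_0)\le F(x_0,p,B^+)-F(y_0,q,B^-).
\]
\end{lemma}

\begin{proof}
\emph{Step 1 (Removing the noise).} Centre the $x$ and $y$ coordinates at $x_0$ and $y_0$, assume $g(0,0)=\psi(t_0)=0$, and write $S=S_{t_0,t}$. Let $Q$ be the quadratic form with Hessian $D^2g(0,0)+3\theta I$, and let $C_0$ be as above. For $M>2C_0$ set
\[
f^+_b(x)=p\cdot x+\tfrac M2|x-b|^2,\qquad f^-_b(y)=q\cdot y-\tfrac M2|y-b|^2 .
\]
By Taylor's formula and Young's inequality, for large $M$ and small $r$,
\begin{equation}\label{eq:split}
g(x,y)+\tfrac\theta2\big(|x|^2+|y|^2\big)\le f^+_{b_1}(x)-f^-_{b_2}(y)+Q(b_1,b_2)\qquad\text{for }|x|,|y|\le2r
\end{equation}
and all $b_1,b_2$. We also take $r$ so small that the local minimum is a minimum for $|x|,|y|\le r$ and $t$ near $t_0$. Define the upper semicontinuous functions
\[
v_1(b,t)=\max_{x\in K^+_t,\ |x|\le r}\big(-Sf^+_b(x)\big),\qquad
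v_2(b,t)=\max_{y\in K^-_t,\ |y|\le r}Sf^-_b(y),
\]
with $\max\varnothing=-\infty$. By \eqref{eq:split} and Lemma \ref{l:S}(iii), we have $\bS_{t_0,t}g\le Sf^+_{b_1}-Sf^-_{b_2}+Q$ on $\{|x|,|y|\le r\}$ when $(b_1,b_2,t)$ is near $(0,0,t_0)$. Hence
\[
v_1(b_1,t)+v_2(b_2,t)\le Q(b_1,b_2)+\psi(t),\qquad v_1(0,t_0)=v_2(0,t_0)=0 .
\]
Moreover, \eqref{eq:split} with $y=b_1=b_2=0$ gives $f_0^+(x)\ge\frac\theta2|x|^2$ for $x\in K^+_{t_0}$, $|x|\le r$. So if $\delta$ is small, $(b,t)$ is close to $(0,t_0)$ and $v_1(b,t)\ge-\delta$, then every maximizer in the definition of $v_1(b,t)$ is as close to $0$ as we wish.

\emph{Step 2 (Superjets of $v_1$).} Let $(\beta,\ell,B)$ be a superjet of $v_1$ at such a point $(\bar b,\bar t)$, with $B\ge-\frac M2I$, and let $\bar x$ be a maximizer. Put
\[
\Pi(b)=\ell\cdot(b-\bar b)+\tfrac12(B+\theta I)(b-\bar b)\cdot(b-\bar b).
\]
There is $\psi_1\in C^1$ with $\psi_1'(\bar t)=\beta$ such that $v_1-\Pi-\psi_1$ has a local maximum at $(\bar b,\bar t)$. Therefore
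\begin{equation}\label{eq:jointmin}
Sf^+_b(x)+\Pi(b)+\psi_1(t),\qquad(x,t)\in K^+,
\end{equation}
has a local minimum at $(\bar x,\bar b,\bar t)$. Let $x'$ be the foot of the characteristic of $f^+_{\bar b}$ through $(\bar x,\bar t)$. Differentiating \eqref{eq:jointmin} in $b$ and using Lemma \ref{l:S}(ii), we see that $\bar b$ is a critical point of the strictly convex function $b\mapsto f^+_b(x')+\Pi(b)$.

Let $f(x)=\min_b(f_b^+(x)+\Pi(b))$, with minimizer $b(x)$. Then $b(x')=\bar b$, and $f$ is quadratic with
\[
\nabla f(x')=p+M(x'-\bar b),\qquad\|D^2f\|\le M,\qquad D^2f\le B+\theta I .
\]
At each $x$, the functions $f$ and $f^+_{b(x)}+\Pi(b(x))$, the latter with $b(x)$ frozen, have the same value and gradient. By \eqref{eq:S}, their evolutions agree along the characteristic with foot $x$. It now follows from \eqref{eq:jointmin} that $Sf+\psi_1$, restricted to $K^+$, has a local minimum at $(\bar x,\bar t)$. Its gradient there is close to $p$. Thus
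\begin{equation}\label{eq:beta}
\beta\le F\big(\bar x,\nabla S_{t_0,\bar t}f(\bar x),D^2S_{t_0,\bar t}f(\bar x)\big).
\end{equation}

\emph{Step 3 (Conclusion).} The right-hand side of \eqref{eq:beta} is bounded. The matrix in a superjet can always be increased, so $\beta$ is bounded above without any restriction on $B$. By symmetry, the same holds for $v_2$. We may therefore apply the theorem on sums to $\max(v_i,-\delta)$, which is locally constant where $v_i<-\delta$. Passing to the limit in \eqref{eq:beta} along the approximating superjets gives $\beta_1\le F(x_0,p,B_1+\theta I)$. By symmetry, $\beta_2\le-F(y_0,q,-B_2-\theta I)$. Take $B^+=B_1+\theta I$ and $B^-=-B_2-\theta I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:avoid}]
Let $\Psi$ and $T_0$ be as in Lemma \ref{l:dist}, and put $\Psi=0$ on the diagonal. Since $T_0$ is locally uniform in $s$, it suffices to consider $t\in[s,s+T_0]$. Let $\delta(t)$ be the smaller of $1/16$ and
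\[
\min\big\{\Psi(x,y,t):x\in K^+_t,\ y\in K^-_t,\ |x-y|\le1/4\big\}.
\]
Then $\delta(s)>0$. The function $\delta$ is lower semicontinuous because $K^\pm$ are closed, and it is left continuous by (a). We claim that $m(t):=e^{\Lambda(t-s)}\delta(t)\ge\delta(s)$ if $\Lambda$ is large.

Suppose not. Then, for some $c\in(0,\delta(s))$, there is a first time $t_1$ with $m(t_1)\le c$. By left continuity, $m(t)\to c$ as $t\uparrow t_1$. Put $\iota(t)=\alpha/(t_1-t)$. For small $\alpha>0$, the function $m+\iota$ attains its minimum over $[s,t_1)$ at some $t_0>s$, and $0<\delta(t_0)<1/16$. Let $(x_0,y_0)$ realize $\delta(t_0)$, let $r=|x_0-y_0|\in(0,1/8)$, and set
\[
\psi(t)=-e^{-\Lambda(t-s)}\big(m(t_0)+\iota(t_0)-\iota(t)\big).
\]
Then $\Psi+\psi$ has a local minimum at $(x_0,y_0,t_0)$ in the sense of Lemma \ref{l:sums}, and $\psi'(t_0)>\Lambda\delta(t_0)\ge\Lambda r/2$.

Apply Lemma \ref{l:sums} with $g=\Psi(\cdot,\cdot,t_0)$. Let $v_i$ and $v_i'$ be the orthogonal projections of the $i$-th coordinate vector onto $p^\perp$ and $q^\perp$. By Lemma \ref{l:dist}, $|v_i-v_i'|\le Cr$. The first order part of $F$ is Lipschitz in $(x,p)$ for $\frac12\le|p|\le2$. Hence
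\[
\psi'(t_0)\le\sum_{i=1}^d\big(B^+v_i\cdot v_i-B^-v_i'\cdot v_i'\big)+Cr\le C'(r+\theta),
\]
with $C'$ independent of $\Lambda$. Letting $\theta\to0$ gives a contradiction when $\Lambda>2C'$.

If $U$ and $U'$ are two solutions, then $\{U\le c\}$ and $\{U'\ge c'\}$ are disjoint for all $c<c'$. Thus $U'\le U$, and in the same way $U\le U'$.
\end{proof}

\section{The sharp interface limit}\label{s:limit}

Define the half-relaxed limits, with values in $[-\infty,\infty]$, by
\[
z_*(x,t)=\liminf_{\eps\to0,\ (x',t')\to(x,t)}z_\eps(x',t'),\qquad
z^*(x,t)=\limsup_{\eps\to0,\ (x',t')\to(x,t)}z_\eps(x',t').
\]

\begin{theorem}[Sharp interface limit]\label{t:main}
There is an adapted process $U$ which is, almost surely, the unique solution of \eqref{eq:LS}. Almost surely, $z_*>0$ on $\{U>0\}$ and $z^*<0$ on $\{U<0\}$. In particular, on each compact subset of $\{U\neq0\}$ there is $c>0$ such that $|u_\eps-\sign U|\le e^{-c/\eps}$ for all small $\eps$.
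\end{theorem}

Fix a countable dense set $\mathcal C\subset C^\infty(\T^d)$. A \emph{test evolution} on $[s,s']$ is a function $\Xi$ of the form \eqref{eq:Xi}, with $f\in\mathcal C$, with $s$ and $\lambda$ rational and with $s'<\vartheta(f,s)$, such that
\[
\tfrac12<|\nabla\Xi|<2\qquad\text{on }\Sigma:=\{\Xi=0\}\subset\T^d\times[s,s'].
\]
We write $F[\Xi]=F(x,\nabla\Xi,D^2\Xi)$. The main step is the following.

\begin{proposition}[Propagation of the positive phase]\label{p:prop}
Almost surely, the following holds for every test evolution. Suppose that
\begin{enumerate}[\rm(i)]
\item for some $c_0>0$ and all small $\eps$, we have $z_\eps(\cdot,s)\ge c_0$ on a fixed neighbourhood of $\{\Xi(\cdot,s)\ge0\}$;
\item $\lambda<F[\Xi]$ on $\Sigma\cap\{z_*\le0\}$.
\end{enumerate}
Then $z_*>0$ on $\{\Xi>0\}$.
\end{proposition}

\subsection{Proof of Proposition \ref{p:prop}}

We use Lemma \ref{l:taylor} for countably many jet functions only. Proposition \ref{p:corrector} with $q=30$ and the Borel--Cantelli lemma show that, almost surely, for every integer $R$, its conclusions hold on all steps in a bounded time interval once $\eps$ is small. We fix a sample path with these properties. The hypotheses persist when $s'$ is slightly increased, so it suffices to prove the conclusion for times $t<s'$.

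\medskip
\emph{Step 1 (The profile).} The compact set $\Sigma\cap\{\lambda\ge F[\Xi]\}$ lies in $\{z_*>0\}$. After decreasing $c_0$, it has an open neighbourhood $\mathcal N$ on which $z_\eps\ge c_0$ for small $\eps$. Choose $\alpha>0$ such that
\begin{equation}\label{eq:alpha}
\Sigma\cap\big\{F[\Xi]-\lambda\le2\alpha|\nabla\Xi|\big\}\subset\mathcal N .
\end{equation}
Let $\langle p\rangle$ be smooth, positive and equal to $|p|$ for $|p|\ge1/3$, and put $\vr=\Xi/\langle\nabla\Xi\rangle$. Near $\Sigma$, both $|\nabla\vr|^2-1$ and $\delta_k\vr-\vp_k$ are products of $\vr$ with smooth functions of $(x,\Xi,\nabla\Xi,D^2\Xi)$. In particular,
\begin{equation}\label{eq:rho}
\big||\nabla\vr|^2-1\big|+|\delta_k\vr-\vp_k|\le C|\vr|\qquad\text{on }\T^d\times[s,s'].
\end{equation}
For a large integer $M$, define
\[
\chi(r)=\frac r{1+Mr}\quad(r>-1/M),\qquad\chi(r)=-\infty\quad(r\le-1/M),\qquad Z=\chi(\vr).
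\]
The function $\chi$ is concave and increasing, and $\chi<1/M$. By (i), we can choose $M>1/c_0$ so large that $z_\eps(\cdot,s)\ge Z(\cdot,s)$ for small $\eps$. We have $((1+r)^4-1)/r\ge\frac12$ for $r\ge-\frac32$. By \eqref{eq:rho}, we can therefore also arrange that
\begin{equation}\label{eq:khat}
(1+M\vr)^4-|\nabla\vr|^2=\hat\kappa\vr\quad\text{with }2\le\hat\kappa\le C\qquad\text{on }\{\vr\ge-\tfrac3{2M}\}.
\end{equation}
From now on $M$ is fixed. Near $\Sigma$ we have
\begin{equation}\label{eq:kg}
|\nabla Z|^2=1-\kappa Z,\qquad\delta_kZ=\vp_k-\gamma_kZ,
\end{equation}
where $\kappa=\hat\kappa(1+M\vr)^{-3}\ge1$ and $\gamma_k$ are smooth functions of $(x,\Xi,\nabla\Xi,D^2\Xi)$.

We evaluate these quantities on $\Sigma$, where $\nabla Z=\nu=\nabla\Xi/|\nabla\Xi|$. Differentiating the first identity in \eqref{eq:kg} along $\nu$ gives $D^2Z\,\nu\cdot\nu=-\kappa/2$. Next, apply $\delta_k$ to that identity and use $\delta_k\nabla Z=\nabla\delta_kZ+(D\sigma_k)^\top\nabla Z$. This gives
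\[
2\big(\partial_\nu\vp_k-\gamma_k+\nu\cdot D\sigma_k\nu\big)=-\kappa\vp_k,
\qquad\text{that is,}\qquad\gamma_k=\nu\cdot\nabla_xH_k(x,\nu)+\tfrac\kappa2\vp_k .
\]
Finally, $\delta_0Z=\lambda/|\nabla\Xi|$, and $D^2Z=D^2\Xi/|\nabla\Xi|$ as bilinear forms on $\nu^\perp$. Hence
\begin{equation}\label{eq:law}
\Delta Z-\delta_0Z+\frac\kappa4\big(2+|\vp|^2\big)-\frac12\vp\cdot\gamma=\frac{F[\Xi]-\lambda}{|\nabla\Xi|}\qquad\text{on }\Sigma .
\end{equation}

We shall prove by induction that, for small $\eps$,
\begin{equation}\label{eq:induction}
z_\eps(\cdot,t_n)\ge Z_n\qquad\text{whenever }t_n\le s'.
\end{equation}
The case $n=0$ is settled. Assume \eqref{eq:induction} for some $n$ and start the flow at $t_n$. We must show that $\wt z_\eps\ge\wt Z$ at time $t_{n+1}$. All estimates below are uniform in $n$. We apply Lemma \ref{l:taylor} to $\Xi$, to $\vr$, and to a smooth function of $\vr$ that agrees with $Z$ on $\{\vr\ge-\frac1{2M}\}$. Together with \eqref{eq:rho}, it gives
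\begin{equation}\label{eq:first}
\|\Theta\|_{C^2}\le C\eps L^{5/8},\qquad|\wt\vr-\vr_n-\Theta|\le C\big(\eps L^{5/8}|\vr_n|+\eps^2L^2\big).
\end{equation}
It also shows that the coefficients of $\cL-\Delta$, including $a-I$, are $O(\eps L)$.

\medskip
\emph{Step 2 (A rough subsolution).} Let $J_0=(1+M(1+\sup|\vr|))^{-2}$. For a constant $C_1$ to be chosen, set
\[
m=\frac{J_0}\eps\sqrt{\vr_n^2+\eps^2}-C_1L,\qquad r=\vr_n+(t-t_n)m,\qquad\uz=\chi(r)+\Theta .
\]
We work on $\{r>-1/M\}$, where $J:=\chi'(r)=(1+Mr)^{-2}\ge J_0$. For small $\eps$, we have $\|r-\vr_n\|_{C^1}\le C\eps L$ and $|D^2r|\le CL$, with $C$ independent of $C_1$. Since $|\chi''(r)|=2MJ^{3/2}$, it follows that $\cL\uz\ge-CJ^2L$. By \eqref{eq:khat},
\[
|\nabla\uz|_a^2-1=J^2\big(|\nabla\vr_n|^2-(1+Mr)^4+O(\eps L)\big)=J^2\big(-\hat\kappa_n\vr_n+O(\eps L)\big).
\]
If $|\vr_n|$ exceeds a large multiple of $\eps L$, then $\uz$ has the sign of $\vr_n$ and $|\uz|\ge\eps$. Thus $\vr_n\tanh(\uz/\eps)\ge\frac12|\vr_n|-C\eps L$ in all cases, and
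\[
\mathcal A_\eps[\uz]\ge J^2\big(|\vr_n|/\eps-CL\big).
\]
Where the bracket is negative, we have $J\le2$. For large $C_1$, the right-hand side is therefore at least $Jm=\partial_t(\uz-\Theta)$. So $\uz$ is a subsolution. It equals $Z_n$ at time $t_n$ and tends to $-\infty$ as $r\downarrow-1/M$. Hence
\begin{equation}\label{eq:rough0}
\wt z_\eps\ge\chi(r)+\Theta\qquad\text{on }\T^d\times[t_n,t_{n+1}].
\end{equation}

Where $r$ and $\wt\vr$ both exceed $-1/M$, concavity gives
\[
\chi(r)+\Theta-\chi(\wt\vr)\ge J\big((t-t_n)m+(J^{-1}-1)\Theta+\vr_n+\Theta-\wt\vr\big).
\]
Using \eqref{eq:first} and $|J^{-1}-1|\le C|r|$, we obtain
\begin{equation}\label{eq:rough}
\wt z_\eps-\wt Z\ge J\Big(\eps\big(J_0\tau-CL^{5/8}\big)|\vr_n|-C\eps^2L^2\Big).
\end{equation}
At time $t_{n+1}$, the inequality $\wt\vr>-1/M$ implies $r>-1/M$. This is clear if $\vr_n\ge-\frac1{2M}$, and otherwise $r-\wt\vr\ge J_0\eps L/(2M)-C\eps L^{5/8}>0$. Taking $\tau=L$ in \eqref{eq:rough} thus completes the induction step at all points with $|\vr_n|\ge C_2\eps L$, for a suitable constant $C_2$.

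\medskip
\emph{Step 3 (A corrected subsolution).} Now let $|\vr_n(x_0)|<C_2\eps L$. If $(\xi_{t_{n+1}}(x_0),t_{n+1})\in\mathcal N$, then $\wt z_\eps\ge c_0>\wt Z$ at $(x_0,t_{n+1})$, as required. Otherwise, by \eqref{eq:alpha} and continuity, the left-hand side of \eqref{eq:law} at $(x_0,t_n)$ is at least $2\alpha-o(1)$. We consider this case.

Let $\vp^0,\gamma^0,\kappa^0$ be the values of $\vp,\gamma,\kappa$ at $(x_0,t_n)$, and let $V$ solve \eqref{eq:V} with these parameters. Introduce
\[
y=\frac{x-x_0}\eps,\qquad\eta=\frac{Z_n(x)}\eps,\qquad
\pi(y,\tau)=L^4\exp\Big(\sqrt{1+|y|^2}+(d+6)\tau-L^2\Big).
\]
Then $\partial_\tau\pi\ge\Delta_y\pi+5|\nabla_y\pi|$. In the region $\mathcal Q=\{\pi\le L^4,\ 0\le\tau\le L\}$, define
\[
\uz'=Z_n+\Theta+\eps^2\big(V(\eta,\tau)-\pi(y,\tau)\big)+\big(\Delta Z_n(x_0)-\alpha\big)(t-t_n).
\]
We show that $\uz'$ is a subsolution in $\mathcal Q$. There $|y|\le L^2$ and $|\eta|\le CL^2$.

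Put $E=Z_n+\Theta-\wt Z$. By \eqref{eq:kg}, we have $\vp_k-\delta_kZ=\gamma_kZ$ and $\delta_l(\gamma_kZ)=\vp_l\gamma_k+O(|Z|)$. Lemma \ref{l:taylor} therefore gives $E=\eps(\gamma_kZ)_nW^k+O(\eps^2L^2)$ in $C^2$. At the centre it gives, with $\eta_0=Z_n(x_0)/\eps$,
\begin{equation}\label{eq:E}
E(x_0,t_{n+1})=\eps^2\big(\eta_0\,\gamma^0\cdot W_L+\vp^0_l\gamma^0_k\mathbb W^{lk}_L\big)-h\,(\delta_0Z)_n(x_0)+o(h).
\end{equation}
By the first expansion and \eqref{eq:Vbounds}, the difference $v=\uz'-\wt Z$ satisfies in $\mathcal Q$
\begin{align*}
v&=O(\eps^2L^4),\\
\nabla v&=\eps\big(V_\eta+\gamma^0\cdot W\big)\nabla Z_n-\eps\nabla_y\pi+O(\eps^2L^3)=O(\eps L^4),\\
\cL v&=V_{\eta\eta}-\Delta_y\pi+O(\eps L^5).
\end{align*}
Write $\zeta=\eta+\vp^0\cdot W_\tau$. We also have
\begin{gather*}
\wt Z=\eps\zeta+O(\eps^2L^3),\qquad\nabla\wt Z=\nabla Z_n+O(\eps L),\qquad\cL\wt Z=\Delta Z_n(x_0)+o(1),\\
|\nabla\wt Z|_a^2-1=-\wt\kappa\wt Z=-\eps\kappa^0\zeta+O(\eps^2L^4).
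\end{gather*}
The last estimate uses $\wt\kappa=\kappa^0+O(\eps L^2)$, which follows from Lemma \ref{l:taylor} for $\Xi$. Inserting these expansions into \eqref{eq:random} yields
\begin{align*}
\mathcal A_\eps[\uz']={}&\Delta Z_n(x_0)+V_{\eta\eta}+\tanh\zeta\,\Big(2\kappa^0\zeta-4\big(V_\eta+\gamma^0\cdot W\big)\Big)\\
&-\Delta_y\pi+4\tanh\zeta\;\nabla Z_n\cdot\nabla_y\pi+O(\eps L^8)+o(1).
\end{align*}
Since $\eps L^8\to0$, equation \eqref{eq:V} and the inequality for $\pi$ give, for small $\eps$,
\[
\mathcal A_\eps[\uz']\ge\Delta Z_n(x_0)-\alpha+V_\tau-\partial_\tau\pi=\partial_t(\uz'-\Theta).
\]

\medskip
\emph{Step 4 (Conclusion).} At $\tau=0$ we have $\uz'\le Z_n\le\wt z_\eps$. On the lateral boundary of $\mathcal Q$ we have $\pi=L^4$, so $v\le C\eps^2L^3-\eps^2L^4$, whereas $\wt z_\eps-\wt Z\ge-C\eps^2L^3$ by \eqref{eq:rough}. Thus $\uz'\le\wt z_\eps$ in $\mathcal Q$. Since $\pi(0,L)\le1$, we get
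\[
(\wt z_\eps-\wt Z)(x_0,t_{n+1})\ge E(x_0,t_{n+1})+\eps^2V(\eta_0,L)-\eps^2+h\big(\Delta Z_n(x_0)-\alpha\big).
\]
We have $|\eta_0|\le CL$. By \eqref{eq:E} and \eqref{eq:Vmain}, the right-hand side is at least
\[
h\Big(\Big[\Delta Z-\delta_0Z+\frac\kappa4\big(2+|\vp|^2\big)-\frac12\vp\cdot\gamma\Big](x_0,t_n)-\alpha-o(1)\Big)\ge h\big(\alpha-o(1)\big)>0 .
\]
This proves \eqref{eq:induction}. Now \eqref{eq:rough0} holds on every step and shows that $z_*\ge Z>0$ on $\{\Xi>0,\ t<s'\}$. At time $t=s>0$, the lower limit $z_*$ also involves times before $s$. In that case we read (i) as holding for all times in a fixed neighbourhood of $s$, which is how it arises below. \qed

\subsection{Proof of Theorem \ref{t:main}}

We say that a closed set $K$ has \emph{property} (P) if, for every test evolution,
\[
K_s\cap\{\Xi(\cdot,s)\ge0\}=\varnothing\ \text{ and }\ \lambda<F[\Xi]\text{ on }K\cap\Sigma
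\quad\Longrightarrow\quad K\cap\{\Xi>0\}=\varnothing .
\]
By Proposition \ref{p:prop}, the set $\{z_*\le0\}$ has property (P). The hypothesis in (P) says that $K$ misses a certain compact set. Hence (P) passes to decreasing intersections.

\begin{lemma}\label{l:P}
A closed set with property {\rm(P)} is a lower flow.
\end{lemma}

\begin{proof}
\emph{Step 1 (No nucleation).} Let $\mathcal B$ be a closed ball centred at $x_0$. Choose $f\in\mathcal C$ with $f(x_0)>0$, with $\{f\ge0\}\subset\mathcal B$, and with $\frac12<|\nabla f|<2$ on $\{f=0\}$. Choose a rational $\lambda$ below the minimum of $F(\cdot,\nabla f,D^2f)$ on $\{f=0\}$. By continuity of $S$, there are $\delta>0$ and a smaller concentric ball $\mathcal B'$, both locally uniform in $s$, such that \eqref{eq:Xi} is a test evolution on $[s,s+\delta]$, satisfies $\lambda<F[\Xi]$ on $\Sigma$, and is positive on $\mathcal B'$. Thus (P) gives, for rational $s$,
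\begin{equation}\label{eq:ball}
K_s\cap\mathcal B=\varnothing\quad\Longrightarrow\quad K_t\cap\mathcal B'=\varnothing\quad\text{for }s\le t\le s+\delta .
\end{equation}
Since $K$ is closed, this extends to all $s$. Note that $\delta$ and $\mathcal B'$ do not depend on $K$. Condition (a) follows.

\emph{Step 2 (The viscosity inequality).} Let $f,\psi$ be as in (b), with $f(x_0)=\psi(t_0)=0$, and suppose that the inequality in (b) fails. For small $\theta>0$, there is a rational $\lambda$ with
\[
\psi'(t_0)<\lambda<F\big(x_0,\nabla f(x_0),D^2f(x_0)-2\theta I\big).
\]
Near $x_0$, the set $\{f>0\}$ misses $K_{t_0}$. We can therefore find a smooth compact domain that coincides with $\{f\ge\theta|x-x_0|^2\}$ near $x_0$ and meets $K_{t_0}$ only at $x_0$. Write this domain as $\{f_1\ge0\}$, where $f_1\in C^\infty(\T^d)$ equals $f-\theta|x-x_0|^2$ near $x_0$ and $\frac12<|\nabla f_1|<2$ on $\{f_1=0\}$.

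Set $\Xi_1=S_{t_0,t}f_1+\lambda(t-t_0)$. By Lemma \ref{l:S}(iii), we have $S_{t_0,t}f_1\le S_{t_0,t}f$ on a small ball around $x_0$. Also, $\lambda(t-t_0)<\psi(t)$ for $t$ slightly below $t_0$. Outside this ball, $f_1<0$ on $K_{t_0}$. Hence, for a rational $s<t_0$ close to $t_0$,
\[
K\cap\{\Xi_1\ge0,\ s\le t\le t_0\}=\{(x_0,t_0)\}.
\]
Take a small $\theta'>0$, and then $f'\in\mathcal C$ sufficiently close to $\Xi_1(\cdot,s)+\theta'$. The function $\Xi=S_{s,t}f'+\lambda(t-s)$ is a test evolution on $[s,t_0]$ with $\Xi(x_0,t_0)>0$. The set $K\cap\{\Xi\ge0\}$ lies in a small neighbourhood of $(x_0,t_0)$, in which $\lambda<F[\Xi]$. By (P), $(x_0,t_0)\notin K$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
For rational $c$, solve \eqref{eq:z} with initial value $z_{0,\eps}-c$. Let $K^{-,c}$ and $K^{+,c}$ be the corresponding sets $\{z_*\le0\}$ and $\{z^*\ge0\}$. Together they cover $\T^d\times[0,\infty)$. By Lemma \ref{l:P} and symmetry, $K^{-,c}$ is a lower flow and $K^{+,c}$ is an upper flow. Proposition \ref{p:prop} with $s=0$, applied to the test evolutions from Step 1 above, gives
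\[
K^{-,c}_0=\{z_0\le c\},\qquad K^{+,c}_0=\{z_0\ge c\}.
\]
By Theorem \ref{t:avoid}, $K^{-,c}\cap K^{+,c'}=\varnothing$ for $c<c'$. In particular, $K^{-,c}$ increases and $K^{+,c}$ decreases with $c$. By (a), a flow that is empty at time $0$ stays empty. Hence
\[
U(x,t)=\inf\{c\in\mathbb Q:(x,t)\in K^{-,c}\}
\]
is finite, and for every real $c$,
\[
\{U\le c\}=\bigcap_{c'>c}K^{-,c'},\qquad\{U\ge c\}=\bigcap_{c'<c}K^{+,c'} .
\]
These sets are closed, so $U$ is continuous, and $U(\cdot,0)=z_0$. The first family has property (P) and the second has its symmetric counterpart. By Lemma \ref{l:P}, $U$ is a solution. By Theorem \ref{t:avoid} it is the only one, so it depends neither on the sequence $\eps$ nor on $\mathcal C$. By construction, $U(\cdot,t)$ is measurable with respect to the noise up to any time $t'>t$. Being continuous, $U$ is adapted.

Finally, $K^{-,0}\subset\{U\le0\}$ and $K^{+,0}\subset\{U\ge0\}$, which is the assertion on $z_*$ and $z^*$. The exponential bound follows from $u_\eps=\tanh(z_\eps/\eps)$.
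\end{proof}

\section{Absence of fattening}\label{s:fat}

Let $\Gamma_t=\{U(\cdot,t)=0\}$, and let $|\Gamma_t|$ be its Lebesgue measure.

\begin{theorem}[Absence of fattening]\label{t:fat}
Let $z_0$ be smooth with $\nabla z_0\ne0$ on $\Gamma_0$, and assume \eqref{eq:transversal}. Then the following holds.
\begin{enumerate}[\rm(1)]
\item For every $t\ge0$, almost surely $|\Gamma_t|=0$.
\item Almost surely, $\Gamma_t$ has empty interior for all $t\ge0$.
\item For every $t\ge0$ and $1\le q<\infty$, the whole family $u_\eps(\cdot,t)$, $\eps>0$, converges to $\sign U(\cdot,t)$ in $L^q(\Omega\times\T^d)$ as $\eps\to0$.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{t:fat}}

All objects are functionals of $w$, so we may work on Wiener space.

\medskip
\emph{Step 1 (Location of the interface at small times).} Let $f$ be smooth, with the same sign as $z_0$ and with $|\nabla f|=1$ on $\Gamma_0$. There are $c_1,\Lambda>0$ such that
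\[
\tfrac12<|\nabla f|<2,\qquad|F(\cdot,\nabla f,D^2f)|<\Lambda,\qquad e_kH_k(\cdot,\nabla f)\ge c_1\qquad\text{on }\{|f|\le c_1\}.
\]
We may assume that $\Lambda$ is rational and that $\mathcal C$ contains $\pm f-\theta$ for all rational $\theta$. Apply (P) to $\{U\le0\}$ and $\Xi=S_{0,t}f-\theta-\Lambda t$, and let $\theta\downarrow0$. Together with symmetry, this shows that up to an almost surely positive time,
\[
\{S_{0,t}f>\Lambda t\}\subset\{U(\cdot,t)>0\},\qquad\{S_{0,t}f<-\Lambda t\}\subset\{U(\cdot,t)<0\}.
\]
The equation for $S_{0,t}f$ and the moment estimates in the proof of Lemma \ref{l:taylor} give
\[
s^{-1/2}\big\|S_{0,s}f-f-H_k(\cdot,\nabla f)w^k_s\big\|_\infty\to0\qquad\text{in probability as }s\downarrow0 .
\]
Fix an integer $m\ge1$. It follows that, with probability tending to $1$ as $s\downarrow0$, both inclusions
\begin{equation}\label{eq:location}
\Big\{\pm\big(f+H_k(\cdot,\nabla f)w^k_s\big)>\frac{c_1\sqrt s}{3m}\Big\}\subset\{\pm U(\cdot,s)>0\}
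\end{equation}
hold.

\medskip
\emph{Step 2 (Disjoint interfaces).} For $i=1,\dots,m$, define the shifted path
\[
w^{(i)}_t=w_t+\frac im\,\frac{\min(t,s)}{\sqrt s}\,e,
\]
and let $U^{(i)}$ and $\Gamma^{(i)}_t$ be the corresponding solution and interface. Each shift has Cameron--Martin norm at most $|e|$, whatever the value of $s$. The laws of $w$ and $w^{(i)}$ are therefore equivalent, and both densities have second moment at most $\exp(|e|^2)$. In particular, with probability tending to $1$, \eqref{eq:location} holds for all $m$ shifted paths and $\|H_k(\cdot,\nabla f)w^{(i),k}_s\|_\infty\le c_1/2$.

On $\{|f|\le c_1\}$, passing from $i$ to $i'>i$ increases $f+H_k(\cdot,\nabla f)w^{(i),k}_s$ by at least $c_1\sqrt s/m$. On the complement, all $U^{(i)}(\cdot,s)$ have the sign of $f$ if $s$ is small. On the event just described, we conclude that
\[
\{U^{(i)}(\cdot,s)\ge0\}\cap\{U^{(i')}(\cdot,s)\le0\}=\varnothing\qquad\text{for }i<i'.
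\]
After time $s$, the shifted paths have the same increments. Almost surely they thus generate the same operators $S_{t,t'}$ for $t,t'\ge s$. By Theorem \ref{t:avoid}, the sets $\Gamma^{(1)}_t,\dots,\Gamma^{(m)}_t$ are pairwise disjoint for every $t\ge s$.

\medskip
\emph{Step 3 (Conclusion).} Fix $t>0$. Since $|\T^d|=1$, Step 2 gives $\sum_i\E|\Gamma^{(i)}_t|\le1+o(1)$ as $s\downarrow0$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality,
\[
(\E|\Gamma_t|)^2\le\exp(|e|^2)\,\E|\Gamma^{(i)}_t|\qquad\text{for each }i.
\]
Summing over $i$ and letting $s\downarrow0$ yields $m(\E|\Gamma_t|)^2\le\exp(|e|^2)$. As $m$ is arbitrary, (1) follows; the case $t=0$ is trivial.

By Fubini's theorem, $\{U=0\}$ is almost surely a null set in space-time. Suppose that some $\Gamma_t$ contained a closed ball. Apply \eqref{eq:ball} to $\{U\le-\theta\}$, and its symmetric version to $\{U\ge\theta\}$, and let $\theta\downarrow0$. Then $U$ would vanish on a space-time cylinder, which is impossible. This proves (2).

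Finally, (1), Theorem \ref{t:main} and the bound $|u_\eps|\le1$ give the convergence in (3) along every summable sequence. Every null sequence has a summable subsequence, and the limit does not depend on it. This proves (3). \qed

\end{document}
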